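\documentclass{memo-l}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\numberwithin{equation}{chapter}
\newcommand\bR{\mathbf{R}}
\newcommand\bC{\mathbf{C}}
\newcommand\bZ{\mathbf{Z}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SO{\mathrm{SO}}
\newcommand\dev{\mathbf{dev}}
\newcommand\hol{\mathrm{hol}}

\begin{document}
\frontmatter
\title{Closed affine $3$-manifolds with arbitrary holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The holonomy group of a closed affine surface is virtually abelian. That of a closed affine $3$-manifold is virtually polycyclic if the manifold is complete, and has a fixed point if it is radiant. We show that a general closed affine $3$-manifold obeys no restriction of this kind. For each $k$ we construct one closed $3$-manifold $M_k$ and a free subgroup $F$ of rank $k$ in its fundamental group such that every homomorphism from $F$ to the group of orientation-preserving affine transformations of $\bR^3$ extends to the holonomy of an affine structure on $M_k$. Thus every finitely generated group of such transformations lies in the holonomy group of a closed affine $3$-manifold, and the holonomy group can be dense. We deform the Euclidean structure on the complement of the singular circle of a flat orbifold, extend the result to a manifold with totally geodesic boundary, and twist the doubles of its finite covers.
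\end{abstract}

\maketitle
\tableofcontents
\mainmatter
\setcounter{chapter}{-1}

\chapter{Introduction}

An affine structure on an $n$-manifold $M$ is described by an immersion $\dev:\tilde M\to\bR^n$ that is equivariant under a homomorphism $\hol$ from $\pi_1(M)$ to the affine group. The manifold is {\em complete} if $\dev$ is a diffeomorphism, and {\em radiant} if the holonomy group $\hol(\pi_1(M))$ fixes a point. On an open parallelizable manifold such structures are abundant. A central question of the subject is how much compactness constrains them.

Most answers pass through the holonomy group. By Benz\'ecri \cite{Ben}, a closed affine surface is a torus or a Klein bottle, so its holonomy group is virtually abelian. Fried and Goldman \cite{FG} proved that a complete closed affine $3$-manifold has virtually polycyclic fundamental group. Choi \cite{Choi}, with the work of Barbot \cite{Bar}, proved that a closed radiant affine $3$-manifold is a generalized affine suspension over a real projective surface. In every dimension, Fried, Goldman and Hirsch \cite{FGH} treated nilpotent holonomy groups. They showed that in this case the following are equivalent: completeness, the surjectivity of $\dev$, and the absence of an invariant proper affine subspace. Goldman and Hirsch \cite{GH} studied the Zariski closure of the holonomy group. For recent results on quotients of domains, see \cite{DGH}.

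In the published examples of closed affine $3$-manifolds that we know of, the holonomy group is virtually solvable or has a fixed point. One might therefore hope to classify all closed affine $3$-manifolds by first restricting their holonomy and then applying the results above. We show that this cannot be done.

Let $G$ denote the group of orientation-preserving affine transformations of $\bR^3$, and $G_1$ the subgroup of those whose linear part has determinant $1$.

\begin{thmA}
For every $k\geq 1$ there are a closed orientable $3$-manifold $M_k$ and a free subgroup $F\subset\pi_1(M_k)$ of rank $k$, which is a retract of $\pi_1(M_k)$, with the following property. Every homomorphism $F\to G$ is the restriction of the holonomy homomorphism of an affine structure on $M_k$.

These structures can be taken from one connected family, and for each of them the closure of the holonomy group contains $G_1$.
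\end{thmA}

Neither $M_k$ nor $F$ depends on the homomorphism. The manifold $M_k$ is the double of a $3$-torus from which tubes about finitely many disjoint closed geodesics have been removed.

\begin{corA}
Every finitely generated subgroup of $G$ is contained in the holonomy group of a closed orientable affine $3$-manifold. There are closed affine $3$-manifolds whose holonomy groups are dense in $G$.
\end{corA}

The equivalences of Fried, Goldman and Hirsch then fail for general holonomy groups in every dimension above two.

\begin{corB}
For every $n\geq3$ there is an incomplete closed affine $n$-manifold whose developing map is onto $\bR^n$ and whose holonomy group preserves no proper affine subspace. For $n=3$ it can be chosen so that no finite cover has a nonzero affine vector field, a parallel line field or a parallel plane field.
\end{corB}

Theorem A is in the spirit of the theorem of Gallo, Kapovich and Marden \cite{GKM} on the holonomy of complex projective surfaces. It prescribes the holonomy on a subgroup, not on the whole fundamental group. We do not obtain its analogue for the full affine group in dimensions above three. Nor do we settle Chern's conjecture, or Carri\`ere's cross-section question in dimension four.

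The proof has four steps.
\begin{enumerate}
\item We remove a tube about the singular circle of a Euclidean $3$-orbifold. The remaining manifold $E$ has one boundary torus (Chapter \ref{ch:E}).
\item The cubic form $x_1x_2x_3$ gives an infinitesimal deformation of the linear holonomy of $E$, and we integrate it to a deformation of the affine holonomy. The translation along the singular circle becomes a map that contracts its axis and expands the normal plane (Chapter \ref{ch:def}).
\item Because of these opposite signs, the tube can be replaced by a collar that ends on a totally geodesic torus (Chapter \ref{ch:wall}).
\item The deformed holonomy group has $G_1$ in its closure (Chapter \ref{ch:dense}). We double a finite cover with many boundary tori and twist along each of them. A fixed word in the twists then takes every value in $G$ (Chapter \ref{ch:double}).
\end{enumerate}

Several ingredients have antecedents. Deforming a Euclidean structure on the complement of its singular locus is the method of Porti \cite{Por}. Killing obstructions by restriction to the boundary torus is used by Heusener and Medjerab \cite{HM}. The closest model for our plan is the work of Ballas, Danciger and Lee \cite{BDL}, who deform cusped hyperbolic manifolds to convex projective manifolds with totally geodesic boundary and then double them. Collars that cross an invariant plane occur in the affine and projective tori of Sullivan and Thurston \cite{ST} and Benoist \cite{Bst}. Twisting by a centralizer is bending in the sense of Johnson and Millson \cite{JM}.

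\chapter{Preliminary}\label{ch:prel}

In this chapter we fix notation and state the tools that we use.

Write $V=\bR^3$. The Lie algebra $\mathfrak g$ of $G$ consists of pairs $(X,a)\in\mathfrak{gl}_3\times V$, with
\[ [(X,a),(Y,b)]=([X,Y],\,Xb-Ya). \]
The Lie algebra $\mathfrak g_1$ of $G_1$ is given by $\operatorname{tr}X=0$. It has dimension $11$ and is perfect. Both groups are connected.

An affine representation of a group $\pi$ has the form $\rho(g)x=L(g)x+u(g)$. Here $L$ is a linear representation and $u$ is a cocycle: $u(gh)=u(g)+L(g)u(h)$.

Let $L$ be a homomorphism from $\pi$ to $\GL_3(\bR[t]/(t^{j+1}))$ with reduction $L_0$ modulo $t$. The obstruction to lifting $L$ modulo $t^{j+2}$ is a class in $H^2(\pi;\mathfrak{gl}_3)$, where $\pi$ acts through $L_0$ by conjugation. This class is natural under restriction to subgroups. If $\pi=\pi_1(E)$, then $H^2(\pi;W)\to H^2(E;W)$ is injective for every module $W$, since a $K(\pi,1)$ is obtained from $E$ by attaching cells of dimension at least $3$.

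We quote two theorems.

\begin{thm}[Artin \cite{Art}]\label{thm:artin}
If a system of real polynomial equations has a solution in formal power series in $t$, then it has a solution in convergent power series that agrees with the given one to any prescribed finite order.
\end{thm}

\begin{thm}[Breuillard--Gelander {\cite[Theorem 2.1]{BG}}]\label{thm:BG}
A connected Lie group with perfect Lie algebra has a neighborhood $\Omega$ of the identity, on which $\log$ is defined, with the following property. Finitely many elements of $\Omega$ generate a dense subgroup whenever their logarithms generate the Lie algebra.
\end{thm}

The next lemma is the usual way of making a developing map follow its holonomy.

\begin{lem}\label{lem:ET}
Let $E$ be a compact manifold, possibly with boundary. Let $\rho_t:\pi_1(E)\to G$ be a smooth family of homomorphisms, and $D_0:\tilde E\to\bR^3$ a smooth $\rho_0$-equivariant map. Then $D_0$ extends to a family of $\rho_t$-equivariant maps $D_t$, smooth in $(t,x)$. If $D_0$ is an immersion, then in any such family $D_t$ is an immersion for small $t$.
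\end{lem}

\begin{proof}
Choose a compactly supported smooth function $\phi$ on $\tilde E$ with $\sum_g\phi(g^{-1}x)=1$, and put
\[ D_t(x)=\sum_{g\in\pi_1(E)}\phi(g^{-1}x)\,\rho_t(g)D_0(g^{-1}x). \]
This map is equivariant because affine maps preserve barycenters, and it equals $D_0$ at $t=0$. The last statement need only be checked on a compact fundamental set, where it is an open condition.
\end{proof}

\chapter{A Euclidean manifold with torus boundary}\label{ch:E}

We describe the manifold to be deformed, and show that its cohomology is detected on the boundary.

Let $\Gamma$ be the group generated by the translations $\bZ^3$ and the maps
\[ r(x_1,x_2,x_3)=(x_3,x_1,x_2),\qquad \kappa(x_1,x_2,x_3)=(x_1+\tfrac12,\,-x_2+\tfrac12,\,-x_3). \]
This is the crystallographic group $P2_13$. The conjugates of $\kappa$ by $r$ and $r^2$ are
\[ (-x_1,\,x_2+\tfrac12,\,-x_3+\tfrac12)\quad\text{and}\quad(-x_1+\tfrac12,\,-x_2,\,x_3+\tfrac12). \]
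Modulo $\bZ^3$, these two maps, $\kappa$ and the identity form a four-group normalized by $r$. Hence the translation subgroup of $\Gamma$ is $\bZ^3$, and the linear parts form the tetrahedral group $A_4$. Let $\tau=(1,1,1)$. We also write $\tau$ for the translation by this vector.

\begin{lem}\label{lem:axes}
The points of $\bR^3$ with nontrivial stabilizer in $\Gamma$ form a locally finite union of disjoint lines. These lines form the orbit of $\bR\tau$, whose stabilizer is $\langle r\rangle\times\langle\tau\rangle$.
\end{lem}

\begin{proof}
An element whose linear part has order two changes one coordinate by an element of $\frac12+\bZ$, so it has no fixed point. Thus every nontrivial point stabilizer has order three, and distinct rotation axes are disjoint. They are locally finite because $\Gamma$ acts properly.

Such a stabilizer is conjugate in $\Gamma$ to one generated by $x\mapsto rx+a$ with $a\in\bZ^3$. This map has a fixed point only if $a_1+a_2+a_3=0$. In that case $a\in(1-r)\bZ^3$, and the map is conjugate to $r$. Finally, the stabilizer of $\bR\tau$ in $A_4$ is $\langle r\rangle$, and $\bZ^3\cap\bR\tau=\bZ\tau$.
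\end{proof}

Choose $\epsilon>0$ so that the closed tubes of radius $2\epsilon$ about these lines are disjoint. Remove the open tubes of radius $\epsilon$ from $\bR^3$, and let $E$ be the quotient of the rest by $\Gamma$. It is a compact connected orientable Euclidean $3$-manifold, and $\partial E$ is a torus.

Put $\pi=\pi_1(E)$. Let $\rho_0:\pi\to\Gamma$ be the holonomy, with linear part $L_0$ and translation part $u$. The group $P=\pi_1(\partial E)$ has a basis $\mu,\gamma$. The loop $\mu$ turns through $2\pi/3$ about $\bR\tau$, and $\gamma$ runs parallel to $\bR\tau$, so that
\[ \rho_0(\mu)=r,\qquad\rho_0(\gamma)=\tau. \]
The kernel of $\rho_0$ is the normal closure of $\mu^3$. The group $P$ injects into $\pi$. Indeed, an element of $P$ killed by $\rho_0$ is a power $\mu^{3j}$, and this lifts to a loop linking $\bR\tau$ exactly $j$ times.

\begin{lem}\label{lem:coh}
Let $W$ be a finite-dimensional real representation of $A_4$, regarded as a $\pi$-module. Then the restriction $H^i(E;W)\to H^i(\partial E;W)$ is injective for $i=1,2$.
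\end{lem}

\begin{proof}
Let $c$ be a $1$-cocycle whose class vanishes on $P$. After subtracting a coboundary, $c$ is zero on $P$. Since $\mu^3$ acts trivially on $W$, the cocycle vanishes on the normal closure of $\mu^3$ and descends to $\Gamma$. Its restriction to $\bZ^3$ is an $A_4$-equivariant homomorphism that kills $\tau$. The orbit of $\tau$ spans $\bR^3$, so this restriction is zero. Thus $c$ descends to the finite group $A_4$ and is a coboundary. This proves the case $i=1$.

It follows that $H^1(E,\partial E;W)\to H^1(E;W)$ is zero. The module $W$ is self-dual, so the Poincar\'e dual map $H^2(E,\partial E;W)\to H^2(E;W)$ is zero as well. This proves the case $i=2$.
\end{proof}

\begin{lem}\label{lem:dims}
The space $H^2(E;V)$ is one-dimensional. There is a homomorphism $\chi:\pi\to\bR$ with $\chi(\mu)=1$.
\end{lem}

\begin{proof}
We have $H^2(\partial E;V)=V/(1-r)V$, which is one-dimensional. So $\dim H^2(E;V)\leq1$ by Lemma \ref{lem:coh}. The Euler characteristic of $E$ is zero and $H^0(E;V)=0$, so $H^1(E;V)$ and $H^2(E;V)$ have the same dimension. The cocycle $u$ is not a coboundary, since $u(\gamma)\neq0$ while $L_0(\gamma)=I$. This proves the first statement.

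The vanishing of the Euler characteristic also gives a nonzero homomorphism $\chi:\pi\to\bR$. If $\chi(\mu)=0$, then $\chi$ descends to $\Gamma$. It is then $A_4$-invariant on $\bZ^3$, hence zero on $\bZ^3$, hence zero. So $\chi(\mu)\neq0$, and we normalize.
\end{proof}

\chapter{Deforming the holonomy}\label{ch:def}

We first deform the linear part of $\rho_0$. Then we correct it by a character, so that the translation part can follow.

For $a\in V$ put
\[ T(a)=\begin{pmatrix}0&a_3&a_2\\a_3&0&a_1\\a_2&a_1&0\end{pmatrix}. \]
This is the Hessian of $x_1x_2x_3$ at $a$. Since $A_4$ is orthogonal and preserves this cubic form, $T:V\to\mathfrak{gl}_3$ is $A_4$-equivariant. Hence $\theta=T\circ u$ is a cocycle with values in $\mathfrak{gl}_3$. We have $\theta(\mu)=0$ and $\theta(\gamma)=T(\tau)$. The matrix $T(\tau)$ acts by $2$ on $\bR\tau$ and by $-1$ on $\tau^\perp$.

\begin{lem}\label{lem:lin}
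There is an analytic family of homomorphisms $L_t:\pi\to\GL_3(\bR)$ with
\[ L_t(g)=\bigl(I-t\,\theta(g)+O(t^2)\bigr)L_0(g)\qquad(g\in\pi). \]
\end{lem}

\begin{proof}
The formula defines a homomorphism modulo $t^2$, because $\theta$ is a cocycle. Suppose that it has been extended to a homomorphism $L$ modulo $t^{j+1}$.

The matrix $L(\mu)$ reduces to $r$, so the first standard basis vector is a cyclic vector for it. Hence $L(\gamma)$, which commutes with $L(\mu)$, is a polynomial in $L(\mu)$ with coefficients in $\bR[t]/(t^{j+1})$. Lift $L(\mu)$ and these coefficients arbitrarily modulo $t^{j+2}$. This lifts $L|P$, so the obstruction to lifting $L$ restricts to zero on $P$. By Lemma \ref{lem:coh} the obstruction is zero.

We obtain a formal solution of the equations given by a finite presentation of $\pi$. Now apply Theorem \ref{thm:artin}.
\end{proof}

\begin{prop}\label{prop:aff}
There is an analytic family of homomorphisms $\rho_t:\pi\to G$, starting at $\rho_0$, such that the linear part of $\rho_t(g)$ is $(I-t\,\theta(g)+O(t^2))L_0(g)$ for each $g\in\pi$.
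\end{prop}

\begin{proof}
The manifold $E$ is homotopy equivalent to a finite $2$-complex with one vertex. Let $d(t,s):C^1\to C^2$ be the coboundary map of this complex with coefficients in $V$, twisted by the representation $e^{s\chi}L_t$. The spaces $C^1$ and $C^2$ are fixed and finite-dimensional. The map $d(t,s)$ is analytic in $(t,s)$, and its kernel is the space of cocycles.

By Lemma \ref{lem:dims}, the image of $d(0,0)$ has a one-dimensional complement $\bR c$ in $C^2$. Let $Q$ be a complement to $\ker d(0,0)$ in $C^1$. For small $(t,s)$ the map $d(t,s):Q\to C^2/\bR c$ is an isomorphism. So there is a unique $u(t,s)\in u+Q$ with
\[ d(t,s)\,u(t,s)=f(t,s)\,c \]
for some real number $f(t,s)$. Both $u(t,s)$ and $f(t,s)$ are analytic, and $u(0,0)=u$, $f(0,0)=0$.

Differentiate at the origin in some direction, and let $\dot L$ be the corresponding derivative of $e^{s\chi}L_t$. Then $\dot f\,[c]=[\dot d\,u]$ in $H^2(E;V)$. This class is the obstruction to extending $u$ to a cocycle to first order. By Lemma \ref{lem:coh}, it vanishes if and only if the same obstruction vanishes on $P$.

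On $P$, the cocycle condition for a representation $L$ is
\[ (I-L(\gamma))\,u(\mu)=(I-L(\mu))\,u(\gamma). \]
We have $u(\mu)=0$, $u(\gamma)=\tau$ and $L_0(\gamma)=I$. So the first-order equation is
\[ \dot L(\mu)\,\tau=(I-r)\,\dot u(\gamma), \]
and it can be solved exactly when $\dot L(\mu)\tau$ is orthogonal to $\tau$. In the $s$-direction $\dot L(\mu)=r$ and $\dot L(\mu)\tau=\tau$, so $\partial f/\partial s\neq0$. In the $t$-direction $\dot L(\mu)=0$, so $\partial f/\partial t=0$.

The implicit function theorem now gives an analytic function $s(t)=O(t^2)$ with $f(t,s(t))=0$. Put
\[ \rho_t(g)x=e^{s(t)\chi(g)}L_t(g)\,x+u(t,s(t))(g).\qedhere \]
\end{proof}

\chapter{Obtaining totally geodesic boundary}\label{ch:wall}

In this chapter we realize $\rho_t$ by an affine structure on $E$, and add a collar that ends on a plane.

The linear part of $\rho_t(\mu)$ is $r+O(t^2)$. It has three simple eigenvalues, close to $e^{\pm2\pi i/3}$ and $1$. Its eigencovectors give affine coordinates $(w,v)\in\bC\times\bR$ that depend analytically on $t$. At $t=0$ we take $w$ to be an isometric coordinate on $\tau^\perp$, and $v=\langle x,\tau\rangle/\sqrt3$. Add a constant to $w$ so that $\rho_t(\mu)$ acts linearly on it. Since $\rho_t(\gamma)$ commutes with $\rho_t(\mu)$, we get
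\[ \rho_t(\mu)(w,v)=(e^{A}w,\ e^{a}v+a'),\qquad\rho_t(\gamma)(w,v)=(e^{B}w,\ e^{b}v+b'), \]
with $A,B$ complex and $a,b,a',b'$ real. Proposition \ref{prop:aff} and the eigenvalues of $T(\tau)$ give
\begin{equation}\label{eqn:mult}
A=\tfrac{2\pi i}{3}+O(t^2),\qquad a=O(t^2),\qquad B=t+O(t^2),\qquad b=-2t+O(t^2).
\end{equation}
Also $a'=O(t)$ and $b'=\sqrt3+O(t)$.

The exponential map of the orientation-preserving affine group of the line is an analytic diffeomorphism, and commuting elements have commuting logarithms. So $\rho_t(\mu)$ and $\rho_t(\gamma)$ are the time-one maps of commuting affine vector fields $X_\mu$ and $X_\gamma$, analytic in $t$, whose $w$-components are $Aw$ and $Bw$. Define
\[ \Phi_t(p,q,\varrho)=\exp(pX_\mu+qX_\gamma)(\varrho,0),\qquad(p,q)\in\bR^2,\quad\epsilon\leq\varrho\leq2\epsilon. \]
This map is equivariant for $\rho_t|P$, where $\mu$ and $\gamma$ translate $p$ and $q$ by $1$. At $t=0$ it is $(\varrho e^{2\pi ip/3},\sqrt3\,q)$, which is the developing map of a collar of $\partial E$. Extend $\Phi_t$ equivariantly to all lifts of this collar in $\tilde E$.

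\begin{lem}\label{lem:Et}
For small $t$, the manifold $E$ has an affine structure with holonomy $\rho_t$ whose developing map equals $\Phi_t$ near the boundary.
\end{lem}

\begin{proof}
Let $D_t$ be given by Lemma \ref{lem:ET}, starting from the Euclidean developing map. Let $\beta$ be a smooth function on $E$, supported in the collar and equal to $1$ near $\partial E$. The map $\beta\Phi_t+(1-\beta)D_t$ is $\rho_t$-equivariant and equals $D_0$ at $t=0$. By the same lemma it is an immersion for small $t$.
\end{proof}

Now let $t>0$ be small. Then $b<0$, so $v\mapsto e^bv+b'$ has a unique fixed point $v_*$, and $v_*>0$. The commuting map $v\mapsto e^av+a'$ fixes $v_*$ too. In the affine coordinate $y=1-v/v_*$,
\[ \rho_t(\mu)(w,y)=(e^Aw,\,e^ay),\qquad\rho_t(\gamma)(w,y)=(e^Bw,\,e^by). \]
We use the coordinates $(w,y)$ on $\bR^3$ from now on.

By \eqref{eqn:mult}, the numbers $A$ and $B$ form a real basis of $\bC$. Let $\eta:\bC\to\bR$ be the real linear form with $\eta(A)=a$ and $\eta(B)=b$. The pair $(A,B/t)$ tends to $(2\pi i/3,1)$ as $t\to0$, while $(a,b/t)$ tends to $(0,-2)$. Therefore
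\begin{equation}\label{eqn:sign}
\eta(1)=-2+O(t)<0.
\end{equation}

Let $\mu$ and $\gamma$ act on $\bC\times\bR$ by $(\zeta,y)\mapsto(\zeta+A,e^ay)$ and $(\zeta,y)\mapsto(\zeta+B,e^by)$. This action of $P$ is free and properly discontinuous, because $A$ and $B$ span a lattice. The immersion
\[ \Psi(\zeta,y)=(e^\zeta,y) \]
is equivariant, so $(\bC\times\bR)/P$ is an affine manifold. The plane $y=0$ covers a totally geodesic torus in it. Put
\[ h(\zeta)=\epsilon^{-\eta(1)}e^{\eta(\zeta)},\qquad\tilde C=\{(\zeta,y):0\leq y\leq h(\zeta)\}. \]
The set $\tilde C$ is $P$-invariant, and $\tilde C/P$ is a torus times a closed interval.

\begin{prop}\label{prop:N}
For small $t>0$, one can attach $\tilde C/P$ to $E$ along $y=h(\zeta)$. The result is a compact affine manifold $N$, diffeomorphic to $E$, with holonomy $\rho_t$ and totally geodesic boundary $y=0$.
\end{prop}

\begin{proof}
We have $\Phi_t(p,q,\varrho)=\Psi(\zeta,y)$, where
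\[ \zeta=\log\varrho+pA+qB,\qquad\log y=pa+qb=\eta(\zeta)-\eta(1)\log\varrho. \]
The map $(p,q,\varrho)\mapsto(\zeta,y)$ is a $P$-equivariant embedding, and it sends $\varrho=\epsilon$ onto the graph of $h$. By \eqref{eqn:sign}, it sends $\varrho>\epsilon$ into the region $y>h(\zeta)$. Thus a neighborhood of $\partial E$ in $E$ and the collar $\tilde C/P$ lie on opposite sides of the same torus in $(\bC\times\bR)/P$. Their affine structures therefore fit together.
\end{proof}

Note that the meridian $\mu$ still winds about the line $w=0$ in the collar. The collar does not approach the half-line $w=0$, $y>0$ from which the tube was removed. It spreads out along the punctured plane $y=0$ instead.

\chapter{The density of the holonomy}\label{ch:dense}

We show that the deformation destroys every invariant structure of the Euclidean holonomy, except possibly a volume form.

\begin{prop}\label{prop:dense}
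For all sufficiently small $t>0$ and every subgroup $\pi'$ of finite index in $\pi$, the closure of $\rho_t(\pi')$ contains $G_1$.
\end{prop}

\begin{proof}
We work in the standard coordinates. Let $e_1,e_2,e_3$ be the standard basis, and choose $g_i\in\pi$ such that $\rho_0(g_i)$ is the translation by $e_i$. After conjugation by the homothety $x\mapsto tx$, which normalizes $G_1$, the element $\rho_t(g_i)$ becomes
\[ \exp\bigl(tX_i+O(t^2)\bigr),\qquad X_i=(-T(e_i),\,e_i)\in\mathfrak g_1. \]

The $X_i$ generate $\mathfrak g_1$. Indeed $T(e_i)e_j=T(e_j)e_i$, so
\[ [X_i,X_j]=([T(e_i),T(e_j)],\,0). \]
These brackets span $\mathfrak{so}_3$; for instance, $[T(e_1),T(e_2)]=E_{21}-E_{12}$ in terms of elementary matrices. As an $\mathfrak{so}_3$-module, $\mathfrak g_1$ is the sum of $\mathfrak{so}_3$, the space $S$ of trace-free symmetric matrices, and $V$. The modules $S$ and $V$ are irreducible and not isomorphic. The element $X_1\in S\oplus V$ has a nonzero component in each of them, so it generates $S\oplus V$.

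Since $\mathfrak g_1$ is perfect, it has a basis $Y_1,\dots,Y_{11}$ of iterated brackets of the $X_i$, of lengths $l_j\geq2$. The corresponding iterated commutators of the conjugated elements $\rho_t(g_i)$ belong to $G_1$. By the Campbell--Hausdorff formula they have the form
\[ \exp\bigl(t^{l_j}(Y_j+O(t))\bigr). \]
For small $t>0$ they lie in the neighborhood $\Omega$ of Theorem \ref{thm:BG}, and their logarithms form a basis of $\mathfrak g_1$. Hence $\rho_t(\pi)\cap G_1$ is dense in $G_1$.

The closure of a subgroup of finite index in a dense subgroup of $G_1$ is closed and of finite index in $G_1$. It is thus open, and equals $G_1$ by connectedness.
\end{proof}

We now fix $t>0$ so small that Propositions \ref{prop:N} and \ref{prop:dense} hold, and write $\rho=\rho_t$.

\chapter{Twisted doubles and the proof of Theorem A}\label{ch:double}

We construct a family of affine structures on the double of a finite cover of $N$, and compute their holonomy. A lemma on products of subgroups then finishes the proof.

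In the coordinates $(w,y)$, let $\sigma(w,y)=(w,-y)$. Let $Z\subset G$ be the group of maps
\[ (w,y)\mapsto(e^{\xi}w,\,e^{\lambda}y),\qquad\xi\in\bC,\quad\lambda\in\bR. \]
Both $\sigma$ and $Z$ commute with $\rho(P)$.

For an integer $m\geq1$, let $\pi_m$ be the kernel of $\pi\to\Gamma/m\bZ^3$, and let $N_m$ be the corresponding normal cover of $N$. Topologically, $N_m$ is the torus $\bR^3/m\bZ^3$ with tubes about disjoint closed geodesics removed. The deck group has order $12m^3$ and the image of $P$ in it has order $3m$. So $N_m$ has $4m^2$ boundary tori $T_0,\dots,T_J$, where $J=4m^2-1$.

Let $\tilde T$ be the component of $\partial\tilde N$ stabilized by $P$. Choose $g_j\in\pi$, with $g_0=1$, such that $g_j\tilde T$ covers $T_j$, and put $K=P\cap\pi_m$. A collar of $T_j$ is identified with $\tilde C/K$. Its lift along $g_j\tilde T$ develops by $\rho(g_j)\circ\Psi$.

Let $M$ be the double of $N_m$. It is a closed orientable $3$-manifold. We regard $\tilde N$ as a lift of the first half of $M$, so that $\pi_m\subset\pi_1(M)$. Let $\tilde N_j$ be the lift of the second half that is adjacent to $\tilde N$ along $g_j\tilde T$. Reflection in $g_j\tilde T$ identifies $\tilde N_j$ with $\tilde N$. The resulting map $\tilde N_0\to\tilde N_j$ covers the identity of the second half, so it is the restriction of a deck transformation $\ell_j\in\pi_1(M)$.

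The dual graph of the decomposition of $M$ has two vertices and $J+1$ edges. The elements $\ell_1,\dots,\ell_J$ map to a basis of its fundamental group, and $\pi_m$ maps trivially.

\begin{prop}\label{prop:twist}
There is a continuous family of affine structures on $M$, with parameters $(\xi_j,\lambda_j)\in\bC\times\bR$ for $1\leq j\leq J$, whose holonomy satisfies
\[ \hol|\pi_m=\rho|\pi_m,\qquad\hol(\ell_j)=a_jz_jb_j. \]
Here $z_j\in Z$ is the element with parameters $(\xi_j,\lambda_j)$. The elements $a_j=\rho(g_j)$ and $b_j=\sigma\rho(g_j)^{-1}\sigma$ of $G$ do not depend on the parameters.
\end{prop}

\begin{proof}
Put $\xi_0=\lambda_0=0$. Take two copies of the affine manifold $N_m$. Place the collar of $T_j$ in the first copy into $(\bC\times\bR)/K$ by the inclusion. Place the collar of $T_j$ in the second copy into the same manifold by
\[ (\zeta,y)\mapsto(\zeta+\xi_j,\,-e^{\lambda_j}y). \]
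This map commutes with $K$ and induces the affine map $z_j\sigma$ under $\Psi$. The two collars meet along $y=0$ and together form a neighborhood of that torus. We obtain a closed affine manifold.

Each gluing map is a translation of the torus $\bC/K$. The isotopy $\zeta\mapsto\zeta+s\xi_j$, $0\leq s\leq1$, carried out in the collars of the second copy, identifies this manifold with $M$. The identification is continuous in the parameters.

Let $D$ be the developing map of $N$, and extend it from $\tilde N$ to $\tilde M$. Outside the collars of $\tilde N_j$, identified with $\tilde N$ as above, the extension is $\sigma_j\circ D$, where
\[ \sigma_j=\rho(g_j)\,z_j\sigma\,\rho(g_j)^{-1}. \]
In particular $\sigma_0=\sigma$. By the definition of $\ell_j$ we get $\hol(\ell_j)\,\sigma_0=\sigma_j$, which is the stated formula.
\end{proof}

\begin{lem}\label{lem:prod}
There are an integer $n$ and nonempty open sets $O_1,\dots,O_n\subset G$ such that
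\[ (p_1Zp_1^{-1})(p_2Zp_2^{-1})\cdots(p_nZp_n^{-1})=G \]
whenever $p_i\in O_iZ$ for all $i$.
\end{lem}

\begin{proof}
The subgroup $pZp^{-1}$ depends only on the coset $pZ$, so we may assume that $p_i\in O_i$.

Let $Y=y\,\partial/\partial y$, an element of the Lie algebra of $Z$. The conjugates of $Y$ span an ideal of $\mathfrak g$. This ideal contains a nonzero translation, and hence all translations. Its image in $\mathfrak{gl}_3$ contains a nonscalar matrix of nonzero trace, and hence is $\mathfrak{gl}_3$. So the ideal is $\mathfrak g$, and there are $q_1,\dots,q_{12}\in G$ such that the vectors $\mathrm{Ad}(q_i)Y$ form a basis of $\mathfrak g$.

The map $(s_1,\dots,s_{12})\mapsto\prod_iq_i\exp(s_iY)q_i^{-1}$ is a local diffeomorphism at $0$. By the inverse function theorem with parameters, there are relatively compact open neighborhoods $Q_i$ of $q_i$ and a symmetric open neighborhood $U$ of the identity such that
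\[ U\subset(p_1Zp_1^{-1})\cdots(p_{12}Zp_{12}^{-1})\qquad\text{whenever }p_i\in Q_i. \]
Call any product of this form a {\em block}. A block also contains its first factor $p_1Zp_1^{-1}$.

Give $\bC\times\bR$ its standard Euclidean metric. Let $\mathcal C$ be the compact set of orientation-preserving isometries that move the origin by at most $1$. Since $G$ is connected, there is $l$ such that $U^l$ contains the compact set $\mathcal C\,\overline{Q}_1^{\,-1}\cup\overline{Q}_1\,\mathcal C$. For $c,c'\in\mathcal C$, $z\in Z$ and $p\in Q_1$ we have
\[ czc'=(cp^{-1})(pzp^{-1})(pc'). \]
So the product of any $2l+1$ blocks contains $\mathcal CZ\mathcal C$.

It remains to check that $G=(\mathcal CZ\mathcal C)^5$. A linear element of $G$ has the form $o\,d\,o'$ with $o,o'\in\SO(3)$ and $d$ positive diagonal. The matrix $d$ is a product of three $\SO(3)$-conjugates of scalings of the $y$-axis. So linear elements lie in $(\mathcal CZ\mathcal C)^3$. A nonzero translation has the form $zcz^{-1}$, with $c$ a unit translation and $z\in Z$ a homothety. So translations lie in $(\mathcal CZ\mathcal C)^2$.

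Thus any product of $5(2l+1)$ blocks is $G$. Take $n=60(2l+1)$, and let the $O_i$ run periodically through $Q_1,\dots,Q_{12}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $n$ be as in Lemma \ref{lem:prod}. Choose $m$ with $4m^2-1\geq kn$, and let $M_k$ be the double of $N_m$. We construct a word $\omega_1$ that involves $\ell_1,\dots,\ell_n$.

Choose $\nu_1,\dots,\nu_n\in\pi_m$ in turn so that
\[ p_i=\rho(\nu_1)a_1b_1\cdots\rho(\nu_{i-1})a_{i-1}b_{i-1}\,\rho(\nu_i)a_i\in O_iZ. \]
This is possible for the following reason. Write $p_i=p\,\rho(\nu_i)a_i$, where $p\in G$ is already chosen. The determinant takes every positive value on $Z$, so $pG_1a_i$ meets the open set $O_iZ$. By Proposition \ref{prop:dense}, the set $p\,\rho(\pi_m)a_i$ meets it too.

Put $\omega_1=\nu_1\ell_1\nu_2\ell_2\cdots\nu_n\ell_n\in\pi_1(M_k)$. By Proposition \ref{prop:twist},
\[ \hol(\omega_1)=(p_1z_1p_1^{-1})(p_2z_2p_2^{-1})\cdots(p_nz_np_n^{-1})\cdot p_nb_n. \]
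By Lemma \ref{lem:prod}, this takes every value in $G$ as $z_1,\dots,z_n$ range over $Z$.

Construct $\omega_i$ in the same way from $\ell_{(i-1)n+1},\dots,\ell_{in}$, for $2\leq i\leq k$. The holonomies of the different $\omega_i$ depend on disjoint sets of parameters. So $(\hol(\omega_1),\dots,\hol(\omega_k))$ takes every value in $G^k$.

Let $F=\langle\omega_1,\dots,\omega_k\rangle$. In the fundamental group of the dual graph, $\omega_i$ maps to $\ell_{(i-1)n+1}\cdots\ell_{in}$. These images are part of a basis, so $F$ is free on the $\omega_i$. Define a homomorphism from the fundamental group of the graph to $F$ by sending $\ell_{in}$ to $\omega_i$ for $1\leq i\leq k$, and the other $\ell_j$ to $1$. Its composition with the projection of $\pi_1(M_k)$ is a retraction onto $F$.

The parameter space is connected. Every holonomy group in the family contains $\rho(\pi_m)$, whose closure contains $G_1$.
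\end{proof}

\begin{proof}[Proof of Corollary A]
Send $\omega_1,\dots,\omega_k$ to generators of the given subgroup. For the second statement, take the homotheties of ratios $2$ and $3$ as generators. The closure of the holonomy group then contains $G_1$ and all positive homotheties, so it is $G$.
\end{proof}

\begin{proof}[Proof of Corollary B]
Let $M$ carry one of the structures of Theorem A. Since $G_1$ is transitive on $\bR^3$, the holonomy group has no closed invariant set other than $\emptyset$ and $\bR^3$. In particular it preserves no proper affine subspace. The complement of $\dev(\tilde M)$ is closed and invariant, so it is empty. The holonomy group is not discrete, so $M$ is not complete.

For a finite cover of $M$, the closure of the holonomy group still contains $G_1$. An affine vector field or a parallel distribution on the cover develops to one on $\bR^3$ that is invariant under $G_1$. Such a vector field is zero, and such a distribution has rank $0$ or $3$.

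For $n>3$, take the product of $M$ with a Euclidean torus of dimension $n-3$. It is incomplete and its developing map is onto. The closure of each orbit of its holonomy group contains a translate of $\bR^3\times\bZ^{n-3}$, so no proper affine subspace is invariant.
\end{proof}

\backmatter
\end{document}
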